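# Minimal graphs of bounded 2-dilation are Lipschitz or asymptotic to area-minimizing cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an entire minimal graph of any codimension have bounded 2-dilation. We prove that either its gradient is bounded, or all its tangent cones at infinity are cylinders over area-minimizing hypercones. We also prove the Bernstein theorem in dimensions $n\le7$ for 2-dilation at most $3/2$. These results answer three questions of Ding, Jost and Xin. Along the way we extend the Bombieri–De Giorgi–Miranda gradient estimate to every finite bound on the 2-dilation.

## 1. Introduction

Let $n\ge2$. A *minimal graph* is the graph $M\subset\mathbb R^n\times\mathbb R^m$ of a locally Lipschitz map $u$, assumed stationary for area. Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the singular values of $Du$. The *2-dilation* is at most $\Lambda$ if
$$\lambda_1\lambda_2\le\Lambda\quad\text{almost everywhere.}$$
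This places no bound on $|Du|$, and it holds with $\Lambda=0$ in codimension one.

### Previous results

In codimension one, entire minimal graphs are affine for $n\le7$ [Si], but not for $n\ge8$ [BDG].

In higher codimension, entire minimal graphs with bounded gradient are affine if $n\le3$ (Chern–Osserman, Barbosa, Fischer-Colbrie [FC]), or if $\det(I+Du^TDu)\le9$ [JXY2]. The Lawson–Osserman cone [LO] is a nonflat Lipschitz example with $n=4$ and $\Lambda=5$.

The interior gradient estimate of [BDM] was extended to $\Lambda\le1$ by Wang [W2]. See [D, Wan] for later proofs in that range.

The strongest results I know for bounded 2-dilation are those of Ding, Jost and Xin [DJX]. For entire graphs they prove the following.

* Tangent cones at infinity have multiplicity one. If a tangent cone of such a cone contains a line in $\{0\}\times\mathbb R^m$, then it is a stable cylinder in an $(n+1)$-dimensional subspace.
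* If $n=2$, or if $n\le7$ and $\Lambda<\sqrt2$, then $u$ is affine.
* If $\Lambda<\sqrt2$ and $u$ is not affine, the tangent cones at infinity are "quasi-cylindrical", with singular set of dimension at most $n-7$.

They leave three questions open, in Remark 1.1 and at the end of their introduction.

1. Are these stable cylinders area-minimizing?
2. Can the dimension of their singular sets be bounded for general $\Lambda$?
3. Is the constant $\sqrt2$ sharp?

### New results

The answers are yes, yes and no.

**Theorem A.** *Let $M$ be an entire minimal graph with bounded 2-dilation. Then either $Du$ is bounded, or every tangent cone at infinity is $\Gamma\times\ell$ with multiplicity one. Here $\ell\subset\mathbb R^m$ is a line and $\Gamma\subset\mathbb R^n$ is a nonflat area-minimizing hypercone. In particular, $Du$ is bounded if $n\le7$.*

*In either case, every iterated tangent cone of a tangent cone at infinity is supported on a Lipschitz graph or is an area-minimizing cylinder $\Gamma\times\ell$. Such a cylinder has singular set of dimension at most $n-7$.*

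**Theorem B.** *An entire minimal graph with 2-dilation at most $\Lambda$ is affine in each of these cases:*

1. *$n\le3$ and $\Lambda<\infty$;*
2. *$n\le7$ and $\Lambda\le3/2$;*
3. *$n$ is arbitrary, $\Lambda\le3/2$, and $|u(x)|\le C(1+|x|)$.*

**Theorem C.** *For every $\Lambda<\infty$, a minimal graph over $B_R\subset\mathbb R^n$ with 2-dilation at most $\Lambda$ satisfies*
$$\|Du\|_{L^\infty(B_{R/2})}\le\exp\Big(C(n,m,\Lambda)\big(1+R^{-1}\operatorname{osc}_{B_R}u\big)\Big).$$

The dimensions $3$ and $7$ are sharp, by [LO] and [BDG]. I do not claim that $3/2$ is optimal.

### The idea

Jost, Xin and Yang [JXY1] take the longitude on a sphere, which is not convex, and bend its level sets by adding a function of the transverse variable. The new level sets need to be convex only inside the set where the Gauss map takes its values.

We do the same on the Grassmannian. The largest angle $\theta_1=\arctan\lambda_1$ plays the role of the longitude, and the other angles are the transverse variables. The bent function is
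$$\Phi=\cos\theta_1-\sum_{j\ge2}\sin^2\theta_j .$$
It is superharmonic on $M$ where the tangent plane lies in a thin cusp around the vertical planes. Any finite bound on the 2-dilation puts all sufficiently steep tangent planes in this cusp. The same correction, added to the logarithm of the area element, gives the constant $3/2$.

### Tools

We use standard facts from [S]: monotonicity, the mean value and Michael–Simon inequalities, Allard's compactness and regularity theorems, the constancy theorem, and the theory of minimizing hypersurfaces. The *spine* of a stationary cone is its subspace of translation invariance. A set of negative dimension is empty. We also use four cited results.

* **(F1)** A minimal graph is analytic outside a closed set of dimension at most $n-4$ (see [D]).
* **(F2)** A stable minimal hypercone of dimension at most $6$, with smooth compact connected oriented link, is a hyperplane [Si].
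* **(F3)** For a stationary varifold, the points at which every tangent cone has spine of dimension at most $d$ form a set of dimension at most $d$ (Almgren; see [Wh]).
* **(F4)** If the supports of two stationary integral $(n-1)$-varifolds in an open subset of $\mathbb R^n$ meet in an $\mathcal H^{n-3}$-null set, then they are disjoint (Ilmanen [I]).

## 2. The superharmonic function

Adding zero components to $u$, we may assume $m\ge n$. Points are written $(x,y)$, and $\pi(x,y)=x$. The symbols $\nabla,\Delta,\mu,A$ denote the gradient, Laplacian, area measure and second fundamental form of $M$. Thus $d\mu=v\,dx$, where $v=\prod_i(1+\lambda_i^2)^{1/2}$. We identify functions on $M$ with functions of $x$.

At a smooth point choose orthonormal bases $a_i$, $b_\alpha$ with $Du\,a_i=\lambda_ib_i$. Put $\theta_i=\arctan\lambda_i$, and $\theta_\alpha=0$ for $\alpha>n$. Write $s_\alpha=\sin\theta_\alpha$ and $c_\alpha=\cos\theta_\alpha$. Then
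$$e_i=c_ia_i+s_ib_i,\qquad \nu_\alpha=-s_\alpha a_\alpha+c_\alpha b_\alpha$$
are orthonormal tangent and normal frames. Let $h^\alpha_{ij}=\langle A(e_i,e_j),\nu_\alpha\rangle$.

The tensor $Q=\sum_\alpha dy^\alpha\otimes dy^\alpha$ on $M$ has eigenvalues $s_i^2$. Differentiating it, and using $\operatorname{div}A=0$ (Codazzi and minimality), gives
$$\nabla_kQ_{ij}=s_jc_jh^j_{ik}+s_ic_ih^i_{jk},\qquad (\Delta Q)_{ii}=2\sum_{\alpha,k}(c_\alpha^2-s_i^2)(h^\alpha_{ik})^2. \tag{1}$$

Put $\xi=c_1$, $\tau=\sum_{j>1}s_j^2$ and $\Phi=\xi-\tau$.

**Lemma 1.** *There are positive $\xi_0,C_0$, depending only on $n,\Lambda$, with $C_0\xi_0\le\frac12$ and the following property. At smooth points where $\xi<\xi_0$,*
$$\xi/2\le\Phi\le\xi,\qquad \Delta\Phi\le-(1-C_0\xi)|A|^2\Phi .$$

*Proof.* For $j>1$ we have $s_j\le\Lambda/\lambda_1$, so $\tau\le C\xi^2$. For small $\xi_0$ this gives the first claim, and also $s_1^2-s_j^2\ge\frac12$. In particular $s_1^2$ is a simple eigenvalue, so $\Phi$ is smooth. Set
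$$X=\sum_{i,k}(h^1_{ik})^2,\qquad E=|A|^2-X,\qquad N=\sum_{j>1,\,k}\frac{(s_jc_jh^j_{1k}+s_1\xi h^1_{jk})^2}{s_1^2-s_j^2}.$$

The second variation formula for a simple eigenvalue gives $\Delta s_1^2=(\Delta Q)_{11}+2N$. Also $\nabla_k\xi=-s_1h^1_{1k}$. Since $s_1^2=1-\xi^2$,
$$-\xi\Delta\xi=\xi^2\sum_k(h^1_{1k})^2+\sum_{\alpha>1,\,k}(\xi^2-s_\alpha^2)(h^\alpha_{1k})^2+N .$$
Expand the squares in $N$. The coefficient of $(h^j_{1k})^2$ is at least $s_j^2$, and that of $(h^1_{jk})^2$ is at least $\xi^2$. The cross terms total at least $-4\xi\sqrt{\tau XE}$. Hence
$$-\Delta\xi\ge\xi X-4\sqrt{\tau XE}\ge(\xi-8n\tau)X-\frac E{2n}. \tag{2}$$

Each matrix $h^\alpha$ is trace free, so $(h^\alpha_{11})^2\le(n-1)\sum_{j>1}(h^\alpha_{jj})^2$. Therefore $\sum_{\alpha>1,\,j>1,\,k}(h^\alpha_{jk})^2\ge E/n$. Moreover $N\le4(\tau E+\xi^2X)$. By (1),
$$\begin{aligned}\Delta\tau&=2\sum_{j>1}\sum_{\alpha,k}(c_\alpha^2-s_j^2)(h^\alpha_{jk})^2-2N\\&\ge\Big(\frac{2(1-2\tau)}n-8\tau\Big)E-(2\tau+8\xi^2)X\ \ge\ \frac En-C\xi^2X .\end{aligned}$$
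Adding (2) gives $-\Delta\Phi\ge(1-C_0\xi)\xi X+E/(2n)$. The lemma follows after decreasing $\xi_0$. ∎

Define $w=\big(\log\frac{\xi_0}{4\Phi}\big)_+$ where $\xi<\xi_0$, and $w=0$ elsewhere. This function of the tangent plane vanishes for $\xi\ge\xi_0/2$, and
$$|w-\log(1+\lambda_1)|\le C.$$
By Lemma 1, on the smooth part of $M$ we have, weakly,
$$\Delta w\ge|\nabla w|^2+\tfrac12|A|^2\mathbf 1_{\{w>0\}}.$$
Testing with $\eta^2$ gives
$$\int\eta^2\big(|\nabla w|^2+|A|^2\mathbf 1_{\{w>0\}}\big)\,d\mu\le4\int|\nabla\eta|^2d\mu. \tag{3}$$
The singular set has zero capacity by (F1), and $w$ is locally bounded. So (3) holds for all compactly supported Lipschitz $\eta$, and $w$ is a $W^{1,2}_{\rm loc}$ subharmonic function on all of $M$.

## 3. Area and gradient estimates

This section follows the integral method of [BDM, T, W2]. Let $Z^\alpha=v\,(I+Du^TDu)^{-1}Du^\alpha$. Then
$$Z^\alpha\cdot Df\,dx=\langle\nabla y^\alpha,\nabla f\rangle\,d\mu,\qquad \operatorname{div}Z^\alpha=0,\qquad |Z^\alpha|\le C. \tag{4}$$
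For the bound, note that $Z$ has singular values $vs_ic_i$. Since $\lambda_j^2\le\Lambda$ for $j>1$, we have $vc_1\le C$ and $vs_j\le C(1+\lambda_1)\lambda_j\le C$.

We have $\sum_\alpha|\nabla y^\alpha|^2=\sum_i s_i^2\ge1-v^{-1}$, and hence
$$d\mu\le dx+\sum_\alpha Z^\alpha\cdot Du^\alpha\,dx. \tag{5}$$
Let $\hat u^\alpha$ be $u^\alpha$ truncated at $\pm1$. For compactly supported $f\ge0$, integration by parts gives
$$\int_{\{|y|<1\}}f\,d\mu\le\int f\,dx-\sum_\alpha\int\hat u^\alpha Z^\alpha\cdot Df\,dx. \tag{6}$$

Take $f$ to be a cutoff function, then translate and rescale. For entire graphs this gives the area bound of [DJX], and (3) then gives a second bound:
$$\mu(B_r(p))\le Cr^n,\qquad \int_{B_r(p)}\big(|\nabla w|^2+|A|^2\mathbf 1_{\{w>0\}}\big)d\mu\le Cr^{n-2}. \tag{7}$$

**Proof of Theorem C.** It suffices to bound $w(0)$ for a graph over $B_3$ that is smooth at $0$ and has $u(0)=0$. Let $a$ be its area over $B_2$. Multiplying (5) by a cutoff and integrating by parts gives $a\le C(1+\operatorname{osc}u)$.

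Let $\eta(x)$ be a cutoff supported in $B_{3/2}$ and equal to $1$ on $B_1$. The mean value inequality, (6) with $f=\eta w$, and (4) give
$$w(0)\le C\int_{\{|y|<1\}}\eta w\,d\mu\le C\int_{B_2}w\,dx+C\int\eta|\nabla w|\,d\mu\le Ca .$$
The last step uses $w\le Cv$, Cauchy–Schwarz and (3). ∎

We will also use two inequalities that follow by evaluating $n$-forms on $M$:
$$|\partial_1f|\,dx\le|\nabla f|\,d\mu,\qquad|\partial_1f\,\partial_jg-\partial_jf\,\partial_1g|\,dx\le|\nabla f||\nabla g|\,d\mu. \tag{8}$$

## 4. Limits of graphs

Fix $n,m,\Lambda$. A *limit* is a varifold limit $W$ of entire minimal graphs $M_k=\operatorname{graph}u_k$ with 2-dilation at most $\Lambda$. It is stationary and integral, and the supports converge locally in the Hausdorff sense. By (7), the class of limits is compact. It is closed under translations, dilations and taking tangent cones. From now on, constants may depend on fixed data, but never on $k$.

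Call a plane *vertical* if it is $H\times\ell$, with $H\subset\mathbb R^n$ a hyperplane and $\ell\subset\mathbb R^m$ a line. The graphical planes with $\lambda_1\lambda_2\le\Lambda$, together with the vertical planes, form a compact set. This set contains almost every tangent plane of $W$. On it, $w$ is continuous with values in $[0,\infty]$, and $w=\infty$ exactly at the vertical planes.

Let $W^{\rm v}$ be the part of $W$ with vertical tangent planes, and let $V=V(W)$ be its support.

**Lemma 2.**

(a) *$W^{\rm v}$ is a stationary integral varifold. If $p\in V$, then $0\in V(W')$ for every tangent cone $W'$ of $W$ at $p$.*

(b) *If $p=(x,y)\in\operatorname{spt}W\setminus V$, then for large $k$ the $u_k$ are uniformly Lipschitz on a fixed ball about $x$, and $u_k(x)\to y$.*

(c) *Suppose $M_k-(0,y_k)\to W'$ for some $y_k\in\mathbb R^m$; the case $W'=W$ is allowed. Then every point of $\operatorname{spt}W'$ lying over $\pi(V)$ belongs to $V(W')$.*

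*Proof.* (a) Let $Y$ be a compactly supported vector field. Stationarity and (7) give
$$\Big|\int_{M_k}\min(w/L,1)\operatorname{div}_{M_k}Y\,d\mu\Big|\le C/L.$$
Let $k\to\infty$ and then $L\to\infty$. This shows that $W^{\rm v}$ is stationary. Its density is therefore at least one on $V$, which gives the second claim.

(b) Choose $r$ with $\overline{B_r(p)}\cap V=\emptyset$, and fix a small $\varepsilon>0$. There is $L$ such that, for large $k$ and all $t\ge L$, the function $f(s)=\mu_k(\{w>t\}\cap B_s(p))$ satisfies $f(r)<\varepsilon$.

Let $P_t$ be the perimeter of $\{w>t\}$ in $M_k\cap B_r(p)$. The Michael–Simon inequality gives $f^{1-1/n}\le C_1(P_t+f')$ almost everywhere. If $f(r/2)^{1-1/n}>2C_1P_t$, integration over $(r/2,r)$ gives $f(r)\ge cr^n$, which is false for small $\varepsilon$. Hence $f(r/2)\le CP_t$. Integrating in $t$,
$$\int_{B_{r/2}(p)}(w-L)_+\,d\mu_k\le C\int_{B_r(p)}|\nabla w|\,d\mu_k\le C .$$
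By the mean value inequality, the slope of $M_k$ is uniformly bounded in $B_{r/4}(p)$. Since $M_k$ contains points converging to $p$, the claim follows by integrating along segments.

(c) The slopes of $u_k$ tend to infinity near every point of $\pi(V)$. Apply (b) to $W'$. ∎

Let $V_{\rm reg}$ be the set of points of $V$ where $W$ has density one, and let $V_{\rm sing}=V\setminus V_{\rm reg}$. Near a point of $V_{\rm reg}$, Allard's theorem shows that $W$ is an analytic submanifold and that $M_k$ converges to it smoothly, with one sheet. In particular, $V_{\rm sing}$ is closed.

**Lemma 3.**

(a) *Near $V_{\rm reg}$ we have $W=W^{\rm v}$. Each component $\Sigma$ of $V_{\rm reg}$ is an orientable stable minimal hypersurface of $\mathbb R^n\times L$, for some affine line $L\subset\mathbb R^m$. The direction of $L$ is everywhere tangent to $\Sigma$.*

(b) *Let $W'$ be as in Lemma 2(c). Suppose $(x,y)\in V_{\rm reg}(W)$ and $(x,y')\in V_{\rm reg}(W')$ have tangent planes $H\times\ell$ and $H'\times\ell'$. Then $H=H'$.*

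*Proof.* (a) Near a point of $V_{\rm reg}$, the Jacobian of $\pi$ vanishes on a set of positive measure. By analyticity it vanishes identically, so all nearby tangent planes are vertical.

Thus $x$ has rank $n-1$ and $y$ has rank one on $\Sigma$. So $\Sigma$ is locally the product of a hypersurface and a curve. By minimality the curve is straight, and by connectedness its line is constant.

Orientability follows from the one-sheeted convergence. On the parts of $M_k$ converging to a compact subset of $\Sigma$, we have $\xi\to0$ uniformly. There Lemma 1 and $\Phi>0$ give $(1-o(1))\int|A|^2\eta^2\le\int|\nabla\eta|^2$. Hence $\Sigma$ is stable.

(b) Near $(x,y)$, slice $M_k$ by the level set of the $\ell$-coordinate through $y$. The slices project to hypersurfaces of $\mathbb R^n$. These converge smoothly to a hypersurface tangent to $H$ at $x$. Do the same at $(x,y')$ for the translated graphs.

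If $H\ne H'$, the two projections meet at points $x_k\to x$. But $M_k$ has only one point over $x_k$, and its tangent plane there would converge to both $H\times\ell$ and $H'\times\ell'$. ∎

The next lemma is a form of the multiplicity one theorem of [DJX]. Estimate (7) allows a short proof.

**Lemma 4.** *If a vertical plane $P$ with multiplicity $q\ge1$ is a limit, then $q=1$.*

*Proof.* Write $P=\{x_1=0\}\times\mathbb Re$ with $|e|=1$. Put $t=y\cdot e$, $x=(x_1,x')$ and $U=(-1,1)\times\{|x'|<1\}$. We omit the index $k$.

There are numbers $\varepsilon\to0$ such that the points of $M$ over $U$ with $|y|\le4$ satisfy $|x_1|<\varepsilon$ and $|y-te|<\varepsilon$. On this part of $M$ the tangent planes converge to $P$ in measure.

Fix a smooth nondecreasing function $b$ with $b=0$ on $(-\infty,-1]$ and $b=1$ on $[1,\infty)$. Define a map $U\to\mathbb R/\mathbb Z$ to be $b(t)$ where $|u|<4$, and $0$ where $|u|>3/2$. The two definitions agree on the overlap. Lift it to a function $\varphi:U\to\mathbb R$ with $\varphi=0$ for $x_1\le-\varepsilon$. For $x_1\ge\varepsilon$, $\varphi$ equals an integer $N$.

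*Step 1: $|N|=q$ along a subsequence.* Put $J=v^{-1}\partial_1t$, which is a smooth function of the oriented tangent plane. Define
$$\chi_\pm=\min(w,1)\max(\pm J,0),\qquad\varphi_\pm(x)=\int_{-1}^{x_1}\chi_\pm\partial_1\varphi\,ds .$$
Then $|\nabla\chi_\pm|\le|\nabla w|+C|A|\mathbf 1_{\{w>0\}}$. For $x_1\ge\varepsilon$ we have $\varphi_\pm=\pm\kappa_\pm(x')$ with $\kappa_\pm\ge0$, and $|\varphi_\pm|\le\kappa_\pm$ everywhere. Integration by parts gives $D\varphi_\pm=\chi_\pm D\varphi+R_\pm$, where
$$(R_\pm)_j=\int_{-1}^{x_1}(\partial_j\chi_\pm\,\partial_1\varphi-\partial_1\chi_\pm\,\partial_j\varphi)\,ds .$$
By (7) and (8),
$$\int\big(\kappa_\pm+\sup_{x_1}|R_\pm|\big)\,dx'\le C.$$
So $\kappa_\pm$ is bounded in $W^{1,1}$, and a subsequence converges in $L^1$ to some $\bar\kappa_\pm$.

Let $Z=\sum_\alpha e^\alpha Z^\alpha$, and let $f(x')$ be the average of its first component over $\varepsilon<x_1<2\varepsilon$. We may assume $f\to\bar f$ weakly-$*$ in $L^\infty$. Let $\psi(x_1)$ equal $1$ for $x_1\le\varepsilon$, decrease linearly to $0$ at $2\varepsilon$, and vanish afterwards. Test $\operatorname{div}Z=0$ with $\eta(x')\psi\varphi_\pm$, where $\eta$ has compact support. This gives
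$$\int_{\{|y|<4\}}\eta\chi_\pm b'(t)|\nabla t|^2d\mu=\pm\int\eta\kappa_\pm f\,dx'+O(\varepsilon).$$

The quantities $|\nabla t|$, $|J|$ and $\chi_++\chi_-$ tend to $1$ in measure on $\{|y|<4\}$. Hence the left side is $\int\eta\kappa_\pm\,dx'+o(1)$. It follows that $\bar\kappa_\pm(1\mp\bar f)=0$, and so $\bar\kappa_+\bar\kappa_-=0$. The same convergence gives $\bar\kappa_++\bar\kappa_-=q$, and $\kappa_+-\kappa_--N\to0$ in $L^1$. Thus $|N|=q$ for large $k$.

*Step 2.* Suppose $q\ge2$. We treat $N=q$; the case $N=-q$ is symmetric. The set
$$O=\{|u|>2,\ \varphi=1\}$$
is a union of components of $U\cap\{|u|>2\}$, and it lies in $\{|x_1|<\varepsilon\}$.

Every segment $x'=\text{const}$ contains an interval on which $\varphi$ runs from $1/2$ to $3/2$, staying between these values. At its start $|u|\le3/2$ and $b(t)=1/2$. If $|u|<4$ on the whole interval, then $\varphi-b(t)$ is constant there, contradicting $b\le1$. So $|u|$ runs through $(2,3)$, and it does so inside $O$.

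Take $\eta(x')\ge0$ with integral one. By (8), Cauchy–Schwarz and (7),
$$\int_{O\cap\{|y|<3\}}\eta\,\big|\nabla|y|\big|^2d\mu\ge c>0 . \tag{9}$$

Now let $\rho$ be the radial convex function on $\mathbb R^m$ with $\rho'(r)=\min((r-2)_+,1)$. Test $\operatorname{div}Z^\alpha=0$ with the Lipschitz function $\eta\mathbf 1_O\,\partial_\alpha\rho(u)$, and sum over $\alpha$. We get
$$\int_O\eta\operatorname{tr}_{TM}D^2\rho\,d\mu\le C|O|\le C\varepsilon.$$
The left side is at least the integral in (9), a contradiction. ∎

## 5. The singular set

**Proposition 5.** *For every limit, $\dim V_{\rm sing}\le n-7$.*

*Proof.* We use Federer's dimension reduction. Among the limits that are cones with $0\in V_{\rm sing}$, choose $W$ whose spine $S$ has the largest dimension $d$. By Lemma 2(a) and (F3), it suffices to show $d\le n-7$.

Suppose $d\ge n-6$. By maximality $V_{\rm sing}=S$, since a tangent cone at a point off $S$ has a larger spine. Lemma 4 excludes $d=n$.

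**Case 1: $d\le n-2$.** Each component of $V\setminus S$ is the product of $S$ and a stable hypercone of dimension $n-d\le6$ with smooth compact link. By (F2), its closure is a vertical plane containing $S$.

Suppose there are two such planes, $H\times\ell$ and $H'\times\ell'$. They meet only in $S$, so $H\neq H'$. The spaces $(H\cap H')\times\ell$ and $(H\cap H')\times\ell'$ have dimension $n-1>d$. So both planes have points of $V_{\rm reg}$ over a generic point of $H\cap H'$. This contradicts Lemma 3(b).

Hence $V$ is a single plane, say $\{x_1=0\}\times\ell$. By Lemmas 2(c) and 3(a), the support of the stationary cone $W-W^{\rm v}$ meets $\{x_1=0\}$ only within $S$. Its link in $S^\perp$ is a stationary varifold of positive dimension in a sphere, and it misses an equator. Testing with the spherical gradient of $x_1$ on each open hemisphere shows that this link is zero. So $W$ is a plane of multiplicity one, contradicting $0\in V_{\rm sing}$.

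**Case 2: $d=n-1$.** Now $W$ is a finite sum of half-planes with boundary $S$. At least one is vertical, and the vertical ones have multiplicity one.

Suppose some half-plane is not vertical. We may assume that $\pi(S)=\{x_1=0\}$ and that this half-plane is a graph over $\{x_1>0\}$. Consider the box
$$\{|x_1|\le1,\ |x'|\le1,\ |y|\le\rho\}.$$
Choose $\rho$ so large that the face $|y|=\rho$ meets $\operatorname{spt}W$ only in $V_{\rm reg}$. Then $w\to\infty$ uniformly on the part of $M_k$ in this face.

Follow the curve of $M_k$ over a segment $x'=\text{const}$, starting at $x_1=1$. By Lemma 2(b) it starts in the box, with $w\le C$. By smooth convergence to a vertical half-plane, it contains a point with $x_1=o(1)$ and $|y|>\rho$. So it reaches the face $|y|=\rho$. By (8), the integral of $|\nabla w|$ over the box tends to infinity, contradicting (7).

So all the half-planes are vertical. Since $0\in V_{\rm sing}$, two of them span different planes $H\times\ell$ and $H'\times\ell'$. These planes meet in $S$, which has dimension $n-1$. There are two possibilities.

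*(i) $H=H'=\{x_1=0\}$ and $\ell\neq\ell'$.* The two half-planes are $H\times\mathbb R_+e$ and $H\times\mathbb R_+e'$, with $e,e'$ unit vectors. Near $H\times\{e\}$, the slice $M_k\cap\{y\cdot e=1\}$ projects to a graph over $\{|x'|<1\}$ that converges smoothly to $H$.

By (4), the flux of $\eta(x')Z^\alpha$ through this graph is the integral over the slice of $\eta$ times the conormal derivative of $y^\alpha$. Along a subsequence it tends to $\pm e^\alpha\int\eta$, with the sign independent of $\alpha$. The same holds for $e'$.

The two fluxes differ by the integral of $Z^\alpha\cdot D\eta$ between the two graphs, which tends to zero. So $e'=\pm e$, a contradiction.

*(ii) $\ell=\ell'$ and $H\ne H'$.* Every half-plane is then the product of $S$ and a ray in the 2-plane $\Pi=(H\cap H')^\perp\subset\mathbb R^n$.

Fix a small $\rho>0$. For $s$ in the unit ball of $S$, let $\gamma_s$ be the set of points of $M_k$ that project to $s$ and lie within distance $\rho$ of $S$. For large $k$ and almost every $s$, this is a compact smooth 1-manifold with exactly one endpoint near each ray. Here we use Sard's theorem and (F1).

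The union of the $\gamma_s$ has area at most $C\rho$ for large $k$. By the coarea formula, Cauchy–Schwarz and (7), we can choose $s$ with
$$\int_{\gamma_s}\big(|\nabla w|+|A|\mathbf 1_{\{w>0\}}\big)\le C\sqrt\rho ,$$
where $C$ is independent of $\rho$.

At the endpoints $w\to\infty$. So $w>0$ along every arc of $\gamma_s$, and the tangent plane of $M_k$ varies by at most $C\sqrt\rho$ along each arc. After scaling by $1/\rho$, each arc is therefore $C^1$-close to a diameter of the unit disc in $\Pi$.

The arcs starting on our two nonparallel rays then have projections to $\Pi$ that cross. This gives two points of $M_k$ with the same $x$ and different tangent planes, which is impossible. ∎

## 6. Proof of Theorem A

Let $\Sigma\subset\mathbb R^n\times L$ be a component of $V_{\rm reg}$ for some limit. If $(x,y)\in\Sigma$ and $x\notin\pi(V_{\rm sing})$, then $\{x\}\times L\subset\Sigma$. Such points are dense in $\Sigma$ by Proposition 5. Hence $\overline\Sigma=\Gamma\times L$ for a closed set $\Gamma\subset\mathbb R^n$, which we call a *leaf*.

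The set $\Gamma^*=\pi(\Sigma)$ is a connected, orientable, smooth minimal hypersurface. The remainder $\Gamma\setminus\Gamma^*$ is closed and has dimension at most $n-7$. By the area bound and the usual cutoff argument, $\Gamma$ is stationary and has no boundary as a current. By monotonicity the sets $\overline\Sigma$ are locally finite in number, so their union is $V$.

**Lemma 6.** *Let $\Gamma_1,\Gamma_2$ be supports of stationary integral $(n-1)$-varifolds in an open subset of $\mathbb R^n$. Assume each is a smooth hypersurface $\Gamma_i^*$ outside a closed set of dimension at most $n-7$. Suppose that $\Gamma_1$ meets $\Gamma_2$, but that $\Gamma_1^*$ and $\Gamma_2^*$ nowhere meet transversally. Then a component of $\Gamma_1^*$ lies in $\Gamma_2$.*

*Proof.* By (F4) the smooth parts meet. Near a common point they are graphs whose difference solves a linear elliptic equation. If the difference were not identically zero, Hopf's lemma would give a zero with nonzero gradient, that is, a transversal intersection. So the two agree locally. Analytic continuation finishes the proof, since the singular set of $\Gamma_2$ does not disconnect any component of $\Gamma_1^*$. ∎

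**Proposition 7.** *Let $W$ be a nonzero limit that is a cone. If $V=\emptyset$, its support is an entire Lipschitz graph. Otherwise $W$ is $\Gamma\times\ell$ with multiplicity one, and $\Gamma$ is area-minimizing.*

*Proof.* If $V=\emptyset$, apply Lemma 2(b) at the origin and use homogeneity. Assume now that $V\neq\emptyset$.

*Step 1: $V_{\rm reg}$ is connected.* Each component is a cone, so its line and its leaf both contain the origin. For two different components, with leaves $\Gamma$ and $\Gamma'$, we have $(\Gamma\cap\Gamma')\times\{0\}\subset V_{\rm sing}$. By (F4) the leaves would be disjoint, which is false. So $W^{\rm v}$ is a single cylinder $\Gamma\times\ell$ of multiplicity one.

*Step 2: $W=W^{\rm v}$.* Let $K$ be the support of the stationary cone $W-W^{\rm v}$. By Lemma 3(a), $K\cap V\subset V_{\rm sing}$.

Suppose $p=(0,y)\in K$ with $y\ne0$. By Lemma 2(c), $y\in\ell$. A tangent cone of $W$ at $p$ is invariant under translation by $(0,y)$, so its tangent planes are vertical. By Step 1 it is a multiplicity one cylinder with connected regular part. It contains $\Gamma\times\ell$, so it equals $\Gamma\times\ell$ by the constancy theorem. Then $W-W^{\rm v}$ has density zero at $p$, a contradiction.

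Hence $\pi$ is proper on the cone $K$. So $\pi(K\cap V)$ is closed and has dimension at most $n-7$. Its complement $\Omega$ is connected and meets $\Gamma$.

By Lemma 2(b) and (c), the set $\pi(K\setminus V)$ is open and disjoint from $\Gamma$. It equals $\pi(K)\cap\Omega$, so it is also closed in $\Omega$. It is therefore empty, and $W=W^{\rm v}$.

*Step 3: every $x_0\notin\Gamma$ lies on a leaf, of some limit, that is disjoint from $\Gamma$.* Let $\mathcal F$ be the set of limits of $M_k'-(0,y_k)$, where $y_k\in\mathbb R^m$ and $M_k'$ is any sequence of our graphs converging to $W$. Since $W$ is a cone, $\mathcal F$ is invariant under dilations. It is also invariant under translations in $\mathbb R^m$, and it is closed, by a diagonal argument.

We claim that $x_0\in\pi(V(W'))$ for some $W'\in\mathcal F$. Suppose not. Then all graphs sufficiently close to $W$ are uniformly Lipschitz on a fixed ball about $x_0$. Indeed, otherwise there are graphs $M_k'\to W$ whose slopes tend to infinity at points $x_k\to x_0$. Translate them in $\mathbb R^m$ so that they pass through $(x_k,0)$. By Lemma 2(b), a subsequential limit $W'\in\mathcal F$ has $(x_0,0)\in V(W')$.

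Apply this bound to the dilates $s^{-1}M_k$. They converge to $W$ uniformly for $s$ in compact subsets of $(0,1]$. So the $u_k$ are uniformly Lipschitz on segments $[s_kx_0,x_0]$ with $s_k\to0$.

A subsequential limit $W'\in\mathcal F$ of $M_k-(0,u_k(x_0))$ therefore contains a Lipschitz curve over $[0,x_0]$ in its support. The endpoint $(0,y)$ of this curve lies in $V(W')$, by Lemma 2(c).

A tangent cone $W''$ of $W'$ at $(0,y)$ belongs to $\mathcal F$, and its support contains a point over $x_0$. By Lemma 2(a) and Step 2, $\operatorname{spt}W''=V(W'')$. This is a contradiction, and the claim follows.

So some leaf $\Gamma'$ of a member of $\mathcal F$ passes through $x_0$. By Lemmas 3(b) and 6, either $\Gamma'\subset\Gamma$ or the two are disjoint. Since $x_0\notin\Gamma$, they are disjoint.

*Step 4: $\Gamma$ is minimizing.* We use dilated leaves as barriers, in the manner of Hardt–Simon [HS]. Let $T$ be a mass-minimizing integral current with the same boundary as $\Gamma\cap B_1$. By the convex hull property, $\operatorname{spt}T\subset B_1\cup(\Gamma\cap\partial B_1)$.

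Suppose $x_0\in\operatorname{spt}T\setminus\Gamma$, and take $\Gamma'$ from Step 3. Since $0\notin\Gamma'$, there is a largest $r\ge1$ for which $r\Gamma'$ meets $\operatorname{spt}T$. The intersection is a compact subset of $B_1$, because $r\Gamma'$ misses $\Gamma$.

The smooth parts do not meet transversally, since such an intersection would persist for larger $r$. By Lemma 6, a component of the interior regular set of $T$ lies in $r\Gamma'$. Its closure is then a nonzero stationary varifold with compact support, which is impossible.

Thus $\operatorname{spt}T\subset\Gamma$. The difference between $T$ and $\Gamma\cap B_1$ is a compactly supported cycle in $\Gamma$. It vanishes by the constancy theorem, because $\Gamma^*$ is connected and unbounded. So $\Gamma$ is area-minimizing, and hence so is $\Gamma\times\ell$. ∎

**Proof of Theorem A.** All the cones in the statement are limits, so Propositions 5 and 7 apply to them.

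Suppose $Du$ is unbounded. Then the slopes of any blow-down sequence tend to infinity in every neighbourhood of the origin. By Lemma 2(b), every tangent cone at infinity has $0\in V$, so it is an area-minimizing cylinder $\Gamma\times\ell$.

If $\Gamma$ were a hyperplane, $M$ would have density one at infinity. By monotonicity $M$ would be a plane, contradicting the unboundedness of $Du$. So $\Gamma$ is nonflat, which forces $n\ge8$ [Si]. ∎

## 7. Proof of Theorem B

**Lemma 8.** *Suppose $\lambda_1\lambda_2\le3/2$, and put*
$$F=\log v+\tfrac16\sum_is_i^2 .$$
*Then $\Delta F\ge0$ at smooth points, with equality only where $A=0$.*

*Proof.* We use the formula
$$\Delta\log v=|A|^2+\sum_{i,j,k}\lambda_i\lambda_jh^i_{jk}h^j_{ik}$$
from [FC, W1]; see also [DJX, Proposition 2.1]. Put $p_{\alpha j}=(2+c_\alpha^2+c_j^2)/3$. By (1),
$$\Delta F=\sum_{\alpha,j,k}p_{\alpha j}(h^\alpha_{jk})^2+\sum_{i,j,k}\lambda_i\lambda_jh^i_{jk}h^j_{ik}.$$

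The terms with $\alpha>n$ are squares with positive coefficients. The remaining terms equal $\frac16\sum_{i,j,k}T_{ijk}$. Here, with $a=h^i_{jk}$, $b=h^j_{ik}$ and $c=h^k_{ij}$,
$$\begin{aligned}T_{ijk}={}&(\lambda_ia+\lambda_jb+\lambda_kc)^2+(p_{ij}+p_{ik}-\lambda_i^2)a^2\\&+(p_{ij}+p_{jk}-\lambda_j^2)b^2+(p_{ik}+p_{jk}-\lambda_k^2)c^2 .\end{aligned}$$
By symmetry, it suffices to show that $T_{ijk}>0$ when $i\le j\le k$ and $(a,b,c)\ne0$.

Put $D_j=\lambda_j^2+p_{jj}$, which is an increasing function of $\lambda_j$. We first show that
$$p_{ij}(p_{ij}+D_j)>\lambda_i^2\lambda_j^2\qquad\text{for }i\le j,\ j\ge2. \tag{10}$$
For such indices $\lambda_j^2\le\lambda_i\lambda_j\le3/2$. With $\sigma=s_j^2\le3/5$, we have
$$c_i^2\ge\frac{\lambda_j^2}{\lambda_j^2+9/4}\ge\frac{4\sigma}9,\qquad \lambda_j^2\ge\sigma+\sigma^2.$$
Hence $p_{ij}\ge1-\sigma/5$ and $D_j\ge\frac43+\frac\sigma3+\sigma^2$. Therefore
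$$p_{ij}(p_{ij}+D_j)\ge\Big(1-\frac\sigma5\Big)\Big(\frac73+\frac{2\sigma}{15}+\sigma^2\Big)\ge\frac73-\frac\sigma3+\frac{\sigma^2}2\ge\frac{41}{18}>\frac94 ,$$
which proves (10).

*Case $j\ge2$.* Put $\delta=p_{ij}+p_{jj}-\lambda_j^2$, so that $\delta\ge\frac{22}{25}+\frac{14}{15}-\frac32>0$. Since $\lambda_k\le\lambda_j$,
$$T_{ijk}\ge(\lambda_ia+\lambda_jb+\lambda_kc)^2+(2p_{ij}-\lambda_i^2)a^2+\delta(b^2+c^2).$$
This is positive if $a=0$. If $a\neq0$, minimizing over $b,c$ and using (10) gives
$$T_{ijk}\ge\Big(2p_{ij}-\lambda_i^2+\frac{\lambda_i^2\delta}{\delta+2\lambda_j^2}\Big)a^2=2\Big(p_{ij}-\frac{\lambda_i^2\lambda_j^2}{p_{ij}+D_j}\Big)a^2>0 .$$

*Case $i=j=1<k$.* Here $a=b$, and
$$T_{11k}=2\big[(p_{1k}+D_1)a^2+2\lambda_1\lambda_kac+p_{1k}c^2\big].$$
This is positive definite by (10), since $D_1\ge D_k$.

*Case $i=j=k=1$.* Here $T_{111}=6D_1a^2>0$. ∎

**Proof of Theorem B.** The gradient is bounded, by Theorem A in cases 1 and 2, and by Theorem C in case 3. Case 1 now follows from (F1) and the bounded gradient theorem for $n\le3$ [FC].

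For cases 2 and 3, suppose $u$ is not affine. We use the standard reduction for Lipschitz minimal graphs [FC, W1]. Blowing down, and then blowing up repeatedly at singular points, gives a nonflat minimal cone that is a Lipschitz graph and is smooth outside its spine. Convergence is smooth at regular points by Allard's theorem, so this cone also satisfies $\lambda_1\lambda_2\le3/2$.

On the cone, $F$ is invariant under dilations and under translations along the spine. So it descends to a subharmonic function on a compact smooth link, and is locally constant. By Lemma 8, $A=0$, so the cone is flat. This is a contradiction. ∎
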